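\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mthm*}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\newtheorem{nt}[thm]{Notations}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
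\newcommand{\vgs}{\mathrm{v\!+\!g}}
\newcommand{\RG}{\mathbf{R\Gamma}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\tube}[1]{{]#1[}}
\newcommand{\spe}{\rightsquigarrow}

\begin{document}

\title{\'Etale cohomology of definable sets over non-archimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an \'etale cohomology for the stable completions of Hrushovski and Loeser, over an algebraically closed valued field of any rank and any characteristic. This solves a problem raised by Cubides Kovacsics, Edmundo and Ye. For coefficients prime to the residue characteristic, we prove that the cohomology of every definable set, locally closed or not, is finite and invariant under extension of the field. The Betti numbers in a definable family are definable functions of the parameters, given by formulas which do not depend on the field. The theory agrees with that of Grothendieck on varieties and, in rank one, with that of Berkovich on locally closed sets. We also show that the cohomology of a constructible sheaf on a torus over all convex tropical polyhedra is governed by one finite hyperplane arrangement.
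\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over a complete algebraically closed field of rank $1$, a semi-algebraic subset of the analytification of a variety has a topological cohomology and an \'etale cohomology. The second is much finer: it distinguishes an annulus from a disc, and it sees the genus of a curve with good reduction. Its basic finiteness theorems are due to V.~Berkovich \cite{Be93,Be94} and R.~Huber \cite{Hu96,Hu98}. F.~Martin \cite{Ma} proved finiteness with compact supports for locally closed semi-algebraic sets.

Over a field of arbitrary rank, the place of the analytification of $X$ is taken by the stable completion $\widehat X$ of E.~Hrushovski and F.~Loeser \cite{HL}. P.~Cubides Kovacsics, M.~Edmundo and J.~Ye \cite{CEY} defined the analogue of topological cohomology for $\widehat X$, by means of the $\vgs$-site. They proved that it is finite and invariant when $X$ is locally closed and supports are definably compact. They left the case without supports open, and they raised the problem of developing an \'etale cohomology for these spaces \cite[Section 2.2]{CEY}.

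This article constructs such a theory. We prove finiteness and invariance without supports, and for all definable sets. We also prove that the Betti numbers are first-order invariants. Statements about them can therefore be moved from one valued field to another, and in particular between rank $1$ and higher rank.

The main tool of \cite{CEY}, the retraction of $\widehat X$ onto a skeleton, does not preserve \'etale cohomology and plays no role here. We work instead with nearby cycles over valuation rings, and with the o-minimality of the value group.

\section{Main results}

\subsection{The cohomology theory}

Let $K$ be an algebraically closed field with a non-trivial valuation and value group $\Gamma$. Let $\ell$ be a prime different from the residue characteristic, and put $\Lambda=\ZZ/\ell$. To a definable subset $X$ of a variety $V$ we attach a site whose objects are the $\vgs$-open sets lying over $X$ in \'etale $V$-schemes (Definition \ref{def site}). We denote its cohomology by $H^*_\et(\widehat X,-)$, and later simply by $H^*(X,-)$.

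\begin{mthm*}
Let $X$ be a definable subset of a quasi-projective variety $V$ over $K$, and let $\cF$ be a constructible sheaf of $\Lambda$-modules on $V$.
\begin{enumerate}
\item \emph{Finiteness.} The groups $H^i_\et(\widehat X,\cF)$ are finite, and vanish for $i>2\dim V$.
\item \emph{Invariance.} They do not change when $K$ is replaced by an algebraically closed valued extension.
\item \emph{Definability.} In a definable family, their dimensions take finitely many values, each on a definable set of parameters. For a family over $\ZZ[1/\ell]$, these sets are given by the same formulas for all $K$.
\item \emph{Comparison.} For $X=V$ they are the \'etale cohomology groups of $V$. If $K$ is complete of rank $1$ and $X$ is $\vgs$-locally closed, they are Berkovich's groups $H^i(X^\an,\cF)$.
\end{enumerate}
For $\vgs$-locally closed sets the same statements hold with compact supports.
\end{mthm*}

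This is the combination of Proposition \ref{prop closed}, Theorems \ref{thm berk} and \ref{thm main}, and Corollary \ref{cor transfer}.

\subsection{Applications}\

\smallskip\noindent
(I) Let $\cF$ be a constructible sheaf on $\Gm^m$, for instance the constant sheaf of a closed subvariety, and let $\trop\colon\Gm^m\to\Gamma^m$ be the valuation map. There is a finite arrangement of hyperplanes in $\Gamma^m$ such that the cohomology of $\trop^{-1}(Q)$, for a convex polyhedron $Q$, depends only on which cells $Q$ meets (Theorem \ref{thm poly}). The slopes and the number of faces of $Q$ are unrestricted, so this goes beyond definable families. It is an analogue, in all degrees and with several parameters, of the theorems of A.~Abbes and T.~Saito \cite{AS} and J.~Poineau \cite{Po} on connected components.

\smallskip\noindent
(II) \'Etale Betti numbers obey an Ax--Kochen--Ershov principle. The Betti vectors occurring in a given family are the same for all fields whose residue characteristic is zero or large (Corollary \ref{cor ake}).

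\smallskip\noindent
(III) In any rank, the Betti numbers of a $\vgs$-open subset of a smooth variety satisfy Poincar\'e duality (Corollary \ref{cor transfer}).

\smallskip
In rank $1$, \'etale cohomology in families has been studied by Huber \cite{Hu98} and by I.~Gaisin and J.~Welliaveetil \cite{GW}. K.~Ito \cite{It} and H.~Kato \cite{Ka} studied it through the nearby cycles over general bases of F.~Orgogozo \cite{Or}. Hrushovski and Loeser \cite{HL15} used Martin's theorem to define \'etale Euler characteristics of definable sets.

\subsection{Layout of the article}

Section \ref{sec site} introduces the site and proves proper base change. The reduction to closed points used there is modelled on the theory of the real spectrum \cite{CC,Sc}. Section \ref{sec nearby} identifies the cohomology of a tube with that of nearby cycles. This is the analogue of a theorem of Berkovich, Huber and K.~Fujiwara \cite{Be94,Hu96,Fu}, and the method of passing to very local rings is that of \cite{Hu96,Fu,BM}.

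Section \ref{sec basic} treats closed sets, using a theorem of D.~Hansen and P.~Scholze \cite{HS}, and then sets defined by additional strict inequalities. Section \ref{sec berk} contains the comparison with Berkovich spaces and application (I). In Section \ref{sec general} we deduce from (I) that every definable set has the cohomology of a closed set defined with infinitesimals. The idea of such an approximation comes from real geometry, notably from A.~Gabrielov and N.~Vorobjov \cite{GV}. This step uses fields of higher rank even when $K$ has rank $1$. Section \ref{sec families} draws the consequences.

\section{An \'etale site on definable sets in ACVF}\label{sec site}

\begin{nt}
A \emph{model} is an algebraically closed non-trivially valued field in which $\ell$ has valuation $0$. For a model $K$ we write $v$, $O$, $\fm$, $k$ and $\Gamma$ for the valuation, its ring, maximal ideal, residue field and value group. We use the following standard facts. The theory ACVF eliminates quantifiers, so extensions of models are elementary. Its completions are given by the characteristics of $K$ and $k$. The definable subsets of $\Gamma^m$ are the semi-linear ones.

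Schemes are quasi-compact and separated. Complexes are bounded below complexes of sheaves of $\Lambda$-modules. Derived categories are regarded as $\infty$-categories, so that cones and finite limits are functorial. We write $\RG$ for derived global sections.
\end{nt}

\subsection{Specializations}

Let $V$ be a $K$-scheme. A point $x$ of $\widetilde V$ consists of a point of $V$, with residue field $\kappa(x)$, and a valuation $v_x$ on $\kappa(x)$ extending $v$. We denote its ring by $O_x$ and its value group by $\Gamma_x$. The sets
\[
\{x\in\widetilde U: v_x(f)<v_x(g)\},\qquad U\subseteq V\text{ affine open},\quad f,g\in\cO(U),
\]
are quasi-compact and generate a spectral topology on $\widetilde V$. We write $y\spe x$ if $x$ lies in the closure of $y$. A \emph{locus} is a pro-constructible subset of some $\widetilde V$.

If $V$ is a variety, then $\widetilde V$ is the space of types. Its constructible subsets correspond to the definable subsets of $V$, and we identify the two. The quasi-compact open sets are the $\vgs$-open sets, and sheaves on a constructible set $X$ are the sheaves on $\widehat X$ of \cite[Sections 3 and 5]{CEY}. The words open and closed always refer to this topology.

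A \emph{truncation} of $y\in\widetilde V$ is a pair of convex subgroups $\Delta\subseteq H$ of $\Gamma_y$ with $\Delta\cap\Gamma=0$ and $\Gamma\subseteq H$. Equivalently, it is a pair of rings $O_y\subseteq R\subseteq R'\subseteq\kappa(y)$ with $R\cap K=O$ and $K\subseteq R'$. If $R'$ has a centre on $V$, then this centre, with the valuation induced by $R/\fm_{R'}$, is a specialization of $y$. Indeed, if $v(f)<v(g)$ holds there, then $f$ is a unit of $R'$ and $g/f\in\fm_R\subseteq\fm_{O_y}$. For the same reason, if $R\subseteq R_1\subseteq R_1'\subseteq R'$, the point defined by $(R,R')$ specializes to the point defined by $(R_1,R_1')$.

\begin{lem}\label{lem spec}
Let $p\colon P\to V$ be proper, $y\in\widetilde P$ and $p(y)\spe x$. Then $y$ has a specialization $y_x$ over $x$, given by a truncation, such that $z\spe y_x$ for every specialization $z$ of $y$ over $x$. If $p$ is finite, $y_x$ is the only specialization of $y$ over $x$. In particular every specialization is given by a truncation.
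\end{lem}

\begin{proof}
Let $A$ be the local ring of $V$ at the point underlying $x$, and let $\mathfrak n=\{a\in A:v_x(a)>0\}$. We have a map $A\to\kappa(y)$, and $v_x(a)<v_x(b)$ implies $v_y(a)<v_y(b)$. Let $R'_x=O_y[A]$, and let $R_x$ be the localization of $O_y$ at the prime ideal $\sqrt{\mathfrak nO_y}$.

If $b\in\fm_A$, then $v_y(ab)>0$ for all $a\in A$. Hence $A\to R'_x$ is local. If $v_x(a)=0$, then $v_y(a^j)<v_y(b)$ for all $j\in\ZZ$ and $b\in\mathfrak n$, so $a$ is a unit of $R_x$. It follows that $R_x\cap K=O$. The overrings of $O_y$ are totally ordered, so $R_x\subseteq R'_x$, and this truncation induces $v_x$ on $A$. By the valuative criterion $R'_x$ has a centre on $P$. This defines $y_x$.

Let $z$ be a specialization of $y$ over $x$. The same construction, with the local ring of $P$ at $z$, gives a truncation $(R_z,R'_z)$ defining $z$. Since $R_z\subseteq R_x\subseteq R'_x\subseteq R'_z$, we have $z\spe y_x$. If $p$ is finite, $z$ and $y_x$ lie at the same point of $P$. They are comparable extensions of $v_x$ to an algebraic extension, hence equal.
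\end{proof}

\subsection{The site}

For a locus $X\subseteq\widetilde V$ and a morphism $U\to V$, let $X_U$ be the inverse image of $X$ in $\widetilde U$.

\begin{defn}\label{def site}
The objects of the \emph{\'etale site} of $X$ are the pairs $(U,W)$, with $U\to V$ \'etale and $W$ quasi-compact open in $X_U$. A morphism $(U',W')\to(U,W)$ is a $V$-morphism sending $W'$ into $W$. A family of morphisms is a covering if a finite subfamily is jointly surjective onto $W$. We write $\RG(X,-)$ and $H^*(X,-)$ for the cohomology of this site.
\end{defn}

Coverings are stable under base change because valued fields can be amalgamated. The functor $U\mapsto(U,X_U)$ allows us to pull back \'etale sheaves from $V$ to $X$; we omit pullbacks from the notation. Replacing $V$ by an open subscheme $V'$ with $X\subseteq\widetilde{V'}$ does not change the topos.

\begin{lem}\label{lem open}
If $U\to V$ is \'etale, then $\widetilde U\to\widetilde V$ lifts generizations and is open.
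\end{lem}

\begin{proof}
Let $u$ lie over $x$, and let $y\spe x$ be given by $(R,R')$. Amalgamate the valued fields $\kappa(u)$ and $R'/\fm_{R'}$ over $\kappa(x)$ in a valued field $\Omega$. This selects a point of the closed fibre of $U\times_V\Spec R'$. Its local ring $S'$ is a valuation ring dominating $R'$, with residue field in $\Omega$. The inverse image $S\subseteq S'$ of the valuation ring of $\Omega$ lies over $R$. Choose a valuation ring contained in $S$ and lying over $O_y$. It defines a generization of $u$ over $y$. Images of constructible sets are constructible by quantifier elimination, so openness follows.
\end{proof}

A \emph{geometric point} $\bar x$ of $X$ is a point $x$ together with a valued algebraic closure of $\kappa(x)$. It defines a fibre functor. By Lemma \ref{lem open} and quasi-compactness these functors detect coverings, so they form a conservative family.

Let $X_\alpha\subseteq\widetilde V_\alpha$ be a cofiltered system of loci with affine transition maps. By compactness of the constructible topology, the objects, morphisms and finite coverings of the site of $\varprojlim X_\alpha$ come from a finite stage. By \cite[VI 8.7]{SGA4}, for $\cF$ defined at a finite stage,
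\begin{equation}\label{eq cont}
H^*(\varprojlim X_\alpha,\cF)=\varinjlim H^*(X_\alpha,\cF).
\end{equation}
This applies in particular to decreasing intersections.

The limit $X_{(\bar x)}$ of the neighbourhoods of $\bar x$ is a locus over the strict henselization of $V$. It consists of the points over $X$ which specialize to $\bar x$. By \eqref{eq cont}, the stalk at $\bar x$ of a higher direct image is the cohomology of the inverse image of $X_{(\bar x)}$. In particular, direct image from a closed subset is exact and is extension by zero. We thus have Mayer--Vietoris sequences for finite closed covers as well as for open ones.

\subsection{Proper base change}

\begin{lem}\label{lem local}
If all points of a locus $Y\subseteq\widetilde V$ specialize to one point $y_0\in Y$, then $\RG(Y,\cF)=\RG(\{y_0\},\cF)$ for every complex $\cF$ on $Y$.
\end{lem}

\begin{proof}
An object of the site of $\{y_0\}$ is a pair $(U,\Sigma)$, where $\Sigma$ is any subset of the finite fibre of $\widetilde U$ over $y_0$. Let $Y_\Sigma\subseteq Y_U$ be the set of generizations of points of $\Sigma$. By Zariski's main theorem, $U$ is open in a finite $V$-scheme $\bar U$. By Lemma \ref{lem spec}, $Y_{\bar U}$ is the disjoint union of the sets of generizations of its finitely many points over $y_0$. These sets are pro-constructible, hence constructible, hence open. So $(U,Y_\Sigma)$ is an object of the site of $Y$.

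The functor $(U,\Sigma)\mapsto(U,Y_\Sigma)$ preserves the final object, and it preserves coverings by Lemma \ref{lem open}. It also preserves fibre products. Indeed, let $w$ be a point of $U_1\times_UU_2$ over $Y$ whose projections specialize to $u_1\in\Sigma_1$ and $u_2\in\Sigma_2$. The specialization of $w$ over $y_0$ in $\bar U_1\times_V\bar U_2$ projects to $u_1$ and $u_2$, by uniqueness. It therefore lies in $U_1\times_VU_2$, and in the closed subscheme $U_1\times_UU_2$.

We obtain a morphism of topoi $r\colon Y\to\{y_0\}$. Open sets are stable under generization, so our functor is left adjoint to restriction to $y_0$. Hence $r_*$ is the pullback to $\{y_0\}$. In particular $r_*$ is exact, and the lemma follows.
\end{proof}

\begin{prop}\label{prop closed points}
Let $Y_0$ be a closed subset of a locus $Y$. Suppose that, for each $y\in Y$, all specializations of $y$ in $Y$ have a common specialization in $Y_0$. Then $\RG(Y,\cF)=\RG(Y_0,\cF)$ for every $\cF$.
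\end{prop}

\begin{proof}
It suffices to show that if $\cC$ vanishes on $Y_0$, then $H^*(Z,\cC)=0$ for every closed $Z\subseteq Y$. Otherwise choose $0\neq c\in H^i(Z,\cC)$, with $i$ minimal among all $Z$. By \eqref{eq cont} and Zorn's lemma we may assume that $c$ vanishes on every proper closed subset of $Z$. By Mayer--Vietoris and the minimality of $i$, the set $Z$ is irreducible, so it is the closure of a point. Then Lemma \ref{lem local} gives $H^i(Z,\cC)=H^i(\{y_0\},\cC)=0$ for some $y_0\in Y_0$, a contradiction.
\end{proof}

\begin{thm}[Proper base change]\label{thm pbc}
Let $p\colon P\to V$ be proper, $X\subseteq\widetilde V$ a locus, $Y$ a closed subset of $X_P$, and $\cF$ a complex on $Y$. For a geometric point $\bar x$ of $X$ with field $\Omega$,
\[
(Rp_*\cF)_{\bar x}=\RG(Y_{\bar x},\cF),
\]
where $Y_{\bar x}\subseteq\widetilde{P_\Omega}$ is the fibre, taken over the valued field $\Omega$.
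\end{thm}

\begin{proof}
We may assume that $V$ is strictly local and $X=X_{(\bar x)}$. Let $Y_0\subseteq Y$ be the fibre over the closed point of $X$. Lemma \ref{lem spec} and Proposition \ref{prop closed points} give $\RG(Y,\cF)=\RG(Y_0,\cF)$.

If $p$ is finite, $P$ is a disjoint union of strictly local schemes. Then $\RG(Y_0,\cF)$ is the sum of the stalks at the points of $Y_0$, which proves the theorem in this case. In particular:
\begin{itemize}
\item[(F)] if $p$ is finite and $Y$ has exactly one geometric point over each geometric point of $X$, then $\RG(X,\cG)=\RG(Y,\cG)$ for every $\cG$ on $X$.
\end{itemize}
For general $p$, apply (F) to $Y_0$ and the maps $P_{\kappa'}\to P$, where $\kappa'$ is a finite, hence purely inseparable, extension of the residue field of $V$. Then pass to the limit by \eqref{eq cont}.
\end{proof}

Comparing stalks, we see that for a finite morphism $\varphi\colon P\to V$ and a complex $\cF$ on the scheme $P$,
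\begin{equation}\label{eq finite}
\RG(\varphi^{-1}X,\cF)=\RG(X,\varphi_*\cF).
\end{equation}
For quasi-projective $V$ we may therefore extend $\cF$ by zero and assume $V=\Pp^n$. If $X=Z\setminus Z'$ with $Z'\subseteq Z$ closed definable subsets of $\Pp^n$, we define $H^*_c(X,\cF)$ as the cohomology of the extension by zero of $\cF|_X$. It is the relative cohomology of the pair $(Z,Z')$. By Theorem \ref{thm pbc} it does not depend on the projective compactification of $V$.

\section{Tubes and nearby cycles}\label{sec nearby}

Let $\cX$ be an $O$-scheme, with fibres $j\colon\cX_K\to\cX$ and $i\colon\cX_k\to\cX$, and put $R\Psi=i^*Rj_*$. The \emph{tube} $\tube{\cX}$ is the set of $x\in\widetilde{\cX_K}$ such that $\Spec\kappa(x)\to\cX$ extends to $\Spec O_x$. If $\cU\subseteq\cX$ is affine open, $\tube{\cU}$ is pro-constructible and stable under truncations, hence closed in $\widetilde{\cX_K}$. Taking tubes of open subschemes commutes with finite unions and intersections.

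\begin{fact}[O.~Gabber \cite{Ga92,Ga94}]\label{fact gabber}
If $(A,I)$ is a henselian pair, restriction from $\Spec A$ to $\Spec A/I$ is an isomorphism on the \'etale cohomology of torsion sheaves. Whether $(A,I)$ is henselian depends only on the non-unital ring $I$.
\end{fact}

\begin{thm}\label{thm nearby}
For every complex $\cF$ on $\cX_K$ there is an isomorphism
\[
\RG(\cX_k,R\Psi\cF)\simeq\RG(\tube{\cX},\cF),
\]
natural in $\cX$, in $\cF$ and in $K$.
\end{thm}

\begin{proof}
For an $\cX$-scheme $\cY$, denote the two sides by $F(\cY)$ and $G(\cY)$. Both are Zariski sheaves, the second by closed Mayer--Vietoris. Both take cofiltered limits of affine schemes to colimits. Both are unchanged by a proper morphism which is an isomorphism over $K$; for $F$ this is proper base change for schemes.

Let $\cY$ be affine, and let $\cY'\to\cY$ be affine, \'etale, and an isomorphism modulo $\fm$. By Hensel's lemma, $\tube{\cY'}\to\tube{\cY}$ is bijective on geometric points. Embedding $\cY'$ in a finite $\cY$-scheme and using (F), we get $G(\cY)=G(\cY')$. Let $\cY^h$ be the henselization of $\cY$ along $\fm$. By Fact \ref{fact gabber} we have a diagram
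\[
F(\cY)\xleftarrow{\ \sim\ }\RG(\cY^h_K,\cF)\longrightarrow G(\cY^h)\xleftarrow{\ \sim\ }G(\cY).
\]
It defines a morphism $F\to G$ on affine schemes, hence on all schemes. Let $C$ be its cone.

Suppose that $C\neq0$. Choose $0\neq c\in H^qC(\cY)$ with $q$ minimal. Then $c$ remains non-zero on some member of any open cover, so we may take $\cY=\Spec B$. The class $c$ survives each of the following operations:
\begin{itemize}
\item dividing $B$ by its $O$-torsion;
\item passing to a suitable chart of the blow-up of a finitely generated ideal which meets $O\setminus\{0\}$;
\item localizing at a suitable prime;
\item henselizing along $\fm$;
\item taking a filtered colimit of rings on which $c$ is non-zero.
\end{itemize}
After the first operation, apply the second transfinitely to all such ideals of $B$, then localize, then henselize, and repeat this cycle countably many times. We may thus assume that $B$ is local, $O$-torsion free and henselian along $\fm B$, and that every finitely generated ideal meeting $O\setminus\{0\}$ is principal.

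Let $\fp=\bigcap_{0\neq a\in O}aB$. This is a $K$-vector space and a proper ideal of $B_K$. A principal ideal of a local ring is generated by one member of any generating set. Hence every $b\in B\setminus\fp$ divides a non-zero element of $O$, and any two such elements are comparable under divisibility. So $B_K$ is local with maximal ideal $\fp$, and $R_0=B/\fp$ is a valuation ring of $\kappa=B_K/\fp$.

The ideal $\fm R_0$ is prime, because elements of $\fm$ have roots of all orders. Let $R_1$ be the localization of $R_0$ at this ideal; its maximal ideal is again $\fm R_0$. By Fact \ref{fact gabber}, both $B_K$ and $R_1$ are henselian local rings. Let $y_0\in\tube{\cY}$ be the point defined by $R_1$. If $f,g\in B_K$ and $v_{y_0}(f)<v_{y_0}(g)$, then $f$ is a unit and $g/f\in\fm B$. The inequality therefore holds on all of $\tube{\cY}$, and so every point of $\tube{\cY}$ specializes to $y_0$.

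By Lemma \ref{lem local} and (F), $G(\cY)$ is the cohomology of $\{y_0\}$ viewed over $\Spec\kappa$. As $R_1$ is henselian, this is $\RG(\Spec\kappa,\cF)$. By Fact \ref{fact gabber}, $F(\cY)=\RG(\Spec B_K,\cF)$ restricts isomorphically to the same complex. Hence $C(\cY)=0$, a contradiction.
\end{proof}

Taking $\cX=\Pp^n_O$ and using proper base change over $O$, we get
\begin{equation}\label{eq gaga}
\RG(\Pp^n_K,\cF)=\RG(\widetilde{\Pp^n},\cF).
\end{equation}

\section{Finiteness, invariance and definability for basic sets}\label{sec basic}

From now on $\cF$ is a bounded constructible complex on $\Pp^n$. For a form $f$ of degree $d>0$ we regard $v(f)$ as a function on $\widetilde{\Pp^n}$, by subtracting $d\min_iv(x_i)$. The definable sets are the Boolean combinations of conditions $v(g)\le v(f)$ with $\deg f=\deg g$. The closed ones are the positive combinations. A \emph{basic set} is the intersection of a closed definable set with finitely many sets $\{v(f)<v(g)\}$. A locally closed definable set is a finite union of relatively open basic sets.

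\begin{defn}\label{def family}
A \emph{family} consists of an affine scheme $T$ of finite type over $\ZZ[1/\ell]$, a bounded constructible complex $\cF$ on $\Pp^n_T$, and a formula as above with coefficients in $\cO(T)$. A model $K$ and a point $t\in T(K)$ give a pair $(X_t,\cF_t)$. In a family of closed or basic sets, the formula is required to have the corresponding shape. A function of $(K,t)$ is \emph{definable} if it has finite image and each fibre is given by a parameter-free formula independent of $K$.
\end{defn}

Every pair $(X,\cF)$ over a model belongs to a family. Parameters in $\Gamma$ are allowed, since they can be encoded by factors $\Gm$ of $T$. The \emph{Betti data} of an inclusion $X'\subseteq X$ are the dimensions of all the $H^i(X,\cF)$ and $H^i(X',\cF)$, together with the ranks of the restriction maps. In a family of inclusions, we take the formula for $X$ to be a conjunct of the formula for $X'$.

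\subsection{Closed sets}

By Lemma \ref{lem spec} with $V=\Spec K$, every point of $\widetilde{\Pp^n}$ has a unique closed specialization. The construction shows that, at a closed point $y$, every positive element of $\Gamma_y$ lies between two positive elements of $\Gamma$.

\begin{lem}\label{lem limit}
Let $(Z_\alpha)$ be a filtered decreasing family of closed subsets of $\widetilde{\Pp^n}$ containing a closed set $Z$. If all closed points of $\bigcap Z_\alpha$ lie in $Z$, then $H^*(Z,\cF)=\varinjlim H^*(Z_\alpha,\cF)$.
\end{lem}

\begin{proof}
Combine \eqref{eq cont} with Proposition \ref{prop closed points}.
\end{proof}

The hypothesis holds when weak inequalities defining $Z$ are relaxed by constants tending to $0$. It also holds when conditions $v(f)=\infty$ are replaced by $v(f)\ge D$, with $D$ tending to $\infty$.

\begin{fact}[{\cite[Theorem 1.7 and Proposition 1.8]{HS}}]\label{fact hs}
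Let $P$ be of finite presentation over $\ZZ[1/\ell]$. For a $\ZZ[1/\ell]$-algebra $B$, consider the category of constructible complexes on $P_B$ which are universally locally acyclic over $B$. These categories are stable under base change and commute with filtered colimits in $B$. For $B=O$, restriction to $P_K$ is an equivalence onto the category of constructible complexes, with inverse $Rj_*$.
\end{fact}

\begin{prop}\label{prop closed}
The cohomology of a closed definable set is finite and invariant under extension of models. The Betti data of a family of inclusions of closed sets are definable. Hence the cohomology with compact supports of locally closed sets is finite and invariant, and its dimensions are definable in differences of closed families.
\end{prop}

\begin{proof}
\emph{Step 1.} Call \emph{domain} a positive combination of conditions $v(f)\ge\min(v(g),v(a))$ with $a\in K^\times$. The forms $f,g,ax_0^d,\dots,ax_n^d$ define a morphism to a projective space, and the condition says that the image does not reduce to $[1:0:\dots:0]$. An inclusion of domains is therefore the inverse image of $\tube{\cU'_O}\subseteq\tube{\cU_O}$ under a closed immersion $\varphi\colon\Pp^n\to P$. Here $P$ is a product of projective spaces over $\ZZ[1/\ell]$, and $\cU'\subseteq\cU$ are open in $P$. In a family, $\varphi$ is defined over $T$, while $P$, $\cU$ and $\cU'$ are fixed.

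Put $\cG=\varphi_*\cF$. Fix $(K,t)$ and let $\cK=Rj_*\cG_t$ on $P_O$. By \eqref{eq finite} and Theorem \ref{thm nearby}, the restriction map is
\[
H^*(\cU_k,\cK)\longrightarrow H^*(\cU'_k,\cK).
\]
By Fact \ref{fact hs}, $\cK$ is constructible and commutes with extension of $O$. This gives finiteness and invariance.

By the same fact, $\cK$ comes from a universally locally acyclic complex $\cK_B$ over a finitely generated $\ZZ[1/\ell]$-subalgebra $B\subseteq O$. After enlarging $B$, there are $0\neq b\in B$ and $\tau\colon\Spec B[1/b]\to T$ inducing $t$, such that $\cK_B$ restricts to $\tau^*\cG$. Let $S$ be the closure of the point $B\cap\fm$ in $\Spec B$. By Deligne's generic base change theorem \cite[Th\'eor\`eme 1.9]{De}, the dimensions and ranks of $H^*(\cU_{\bar s},\cK_B)\to H^*(\cU'_{\bar s},\cK_B)$ are constant for $s$ in a dense open subset $S^\circ$ of $S$.

Consider the following condition on a pair $(K',t')$: there is a homomorphism $\beta\colon B\to O'$ with $\beta(b)\neq0$, $\beta^{-1}(\fm')\in S^\circ$ and $t'=\tau(\beta)$. This is a parameter-free formula satisfied by $(K,t)$. If it holds, $\beta^*\cK_B$ is universally locally acyclic with generic fibre $\cG_{t'}$, so it equals $Rj_*\cG_{t'}$. The Betti data at $t'$ and $t$ are then equal. By compactness, finitely many such formulas cover all pairs $(K,t)$. This proves definability for domains.

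\emph{Step 2.} For a closed set $Z$ and $D\in\Gamma$, let $Z_D$ be the domain obtained by replacing each condition $v(f)\ge v(g)$ by $v(f)\ge\min(v(g),D)$. Lemma \ref{lem limit} gives $H^i(Z)=\varinjlim_DH^i(Z_D)$. By Step 1 the dimensions of the terms are bounded. For $Z'\subseteq Z$ we obtain
\[
\operatorname{rk}\bigl(H^i(Z)\to H^i(Z')\bigr)=\max_{D}\ \min_{D'\ge D}\ \operatorname{rk}\bigl(H^i(Z_D)\to H^i(Z'_{D'})\bigr),
\]
which is finite and definable.

Take $Z'=Z$ and choose $D\in\Gamma$ realizing the maximum. It does so in any extension $K'$ as well, so $H^i(Z_D)\to H^i(Z)$ is surjective over $K'$. By invariance for $Z_D$, the map $H^i(Z)\to H^i(Z_{K'})$ is surjective. Its source and target have the same dimension, so it is bijective.
\end{proof}

\subsection{Strict inequalities}

A \emph{quadrant} is a set $\{(\epsilon,D):0<\epsilon\le\epsilon_0,\ D\ge D_0\}$. Every linear inequality has a constant truth value on some quadrant. So a definable subset of $\Gamma^2$ either contains a quadrant or is disjoint from one.

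\begin{lem}\label{lem stab}
Let $Z(\epsilon,D)$ be a family of closed sets over $K$, monotone in each variable. Suppose that, in each variable, the cohomology of a member is the colimit of that of the nearby members on the side where the sets grow. Then all restriction maps are isomorphisms on some quadrant. This remains true, for the same $(\epsilon_0,D_0)$, in every extension of $K$.
\end{lem}

\begin{proof}
By Proposition \ref{prop closed} we may restrict to a quadrant on which the Betti numbers are constant. On a horizontal line, call two points equivalent if the restriction map between them is bijective. This is a definable equivalence relation with convex classes. By the colimit hypothesis, the restriction to a given member from a close enough larger one is surjective, hence bijective. So every class contains an interval.

The set of points which are not interior to their horizontal class therefore contains no horizontal interval. It is thus disjoint from a smaller quadrant. There each horizontal line is one class, since intervals are definably connected. The vertical direction is treated in the same way. The conclusion is first-order by Proposition \ref{prop closed}.
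\end{proof}

Let $X=Z\cap\bigcap_i\{v(f_i)<v(g_i)\}$ be a basic set, with $Z$ closed. Put
\[
X(\epsilon,D)=Z\cap\bigcap_i\{v(f_i)+\epsilon\le v(g_i),\ v(f_i)\le D\}.
\]
These closed sets do not cover the space of types of $X$, but they compute its cohomology.

\begin{prop}\label{prop basic}
For $(\epsilon_0,D_0)$ as in Lemma \ref{lem stab}, the map $\RG(X,\cF)\to\RG(X(\epsilon_0,D_0),\cF)$ is an isomorphism. The cohomology of basic sets is finite and invariant, and the Betti data of a family of inclusions of basic sets are definable.
\end{prop}

\begin{proof}
Lemma \ref{lem stab} applies by Lemma \ref{lem limit}. Let $\cC$ be the extension by zero to $X$ of the restriction of $\cF$ to $X\setminus X(\epsilon_0,D_0)$. We must show that $\RG(X,\cC)=0$. For $y\in X$ put
\[
\epsilon(y)=\min\{\epsilon_0,\ v(g_i)(y)-v(f_i)(y)\}_i,\qquad D(y)=\max\{D_0,\ v(f_i)(y)\}_i .
\]
Let $Y\subseteq\Pp^n\times\Pp^n$ be the definable set of pairs $(x,y)$ with $y\in X$ and $x\in X(\epsilon(y),D(y))$. It has two projections $p,q\colon Y\to X$. The condition on $x$ is a positive combination of weak inequalities, so $Y$ is closed in $\Pp^n\times X$.

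The geometric fibre of $q$ at $\bar y$ is $X(\epsilon(y),D(y))$, taken over an extension of $K$, and its parameters lie in the quadrant. So $p^*\cC$ has no cohomology on it. Theorem \ref{thm pbc} gives $\RG(Y,p^*\cC)=0$. The diagonal is a section of $p$, so $\RG(X,\cC)$ is a direct summand of $\RG(Y,p^*\cC)$ and vanishes.

The same argument applies over any extension, so finiteness and invariance follow from Proposition \ref{prop closed}. Next, a closed subset of $\widetilde{\Pp^n}$ contained in $X$ lies in some $X(\epsilon,D)$. Indeed, the open sets $\bigcap_i\{v(f_i)+\epsilon<v(g_i),\ v(f_i)<D\}$ cover its closed points, hence cover it, and it is quasi-compact. The Betti data of $X'\subseteq X$ are therefore those of $X'(\epsilon',D')\subseteq X(\epsilon,D)$, for $(\epsilon',D')$ in a small enough quadrant and then $(\epsilon,D)$ in a small enough quadrant. This is a first-order description.
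\end{proof}

\section{Relation with Berkovich spaces}\label{sec berk}

\subsection{Comparison}

In this subsection $K$ is complete of rank $1$. For a definable set $X\subseteq\widetilde V$, let $X^\an$ be the set of points of $V^\an$ whose valuation lies in $X$. Let $H^*(X^\an,\cF)$ be the \'etale cohomology of the germ $(V^\an,X^\an)$.

\begin{fact}\label{fact berk}\
\begin{enumerate}
\item[(a)] Let $\nu$ be the projection from the \'etale topos of a germ to its topological space. The stalk of $R\nu_*\cF$ at a point is the Galois cohomology of its completed residue field \cite[4.2.4]{Be93}. Hence $H^*(X^\an,\cF)$ is the cohomology of the restriction to the topological space $X^\an$ of a fixed complex $R\nu_*\cF$ on $V^\an$.
\item[(b)] For an affine $O$-scheme $\cU$ of finite presentation, the pullback $H^*(\cU^h_K,\cF)\to H^*(\tube{\cU}^\an,\cF)$ is bijective \cite[Section 5]{Be94}, \cite[Sections 3.2 and 8.3]{Hu96}.
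\item[(c)] The $\ell$-cohomological dimension of $V^\an$ is at most $2\dim V$. One has $H^*(V,\cF)=H^*(V^\an,\cF)$ for constructible $\cF$. Smooth separated analytic spaces satisfy Poincar\'e duality \cite[Sections 4.2, 7.5 and 7.3]{Be93}.
\end{enumerate}
\end{fact}

\begin{thm}\label{thm berk}
If $X\subseteq\Pp^n$ is definable and locally closed, then $H^*(X,\cF)\simeq H^*(X^\an,\cF)$ and $H^*_c(X,\cF)\simeq H^*_c(X^\an,\cF)$.
\end{thm}

\begin{proof}
The functor $(U,W)\mapsto(U^\an,W^\an)$ defines a morphism of topoi, which gives the comparison map. It is bijective for tubes of affine schemes by Theorem \ref{thm nearby} and Fact \ref{fact berk}(b). It is then bijective for domains, by closed Mayer--Vietoris.

For $Z$ closed, $Z^\an$ is the intersection of the compact sets $Z_D^\an$. By Fact \ref{fact berk}(a) and Lemma \ref{lem limit}, both cohomologies are the colimit over $D$. This settles closed sets, and hence compact supports.

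For $X$ basic, $X^\an$ is the union of an increasing sequence of compact sets $X(\epsilon,D)^\an$, each in the relative interior of the next. Its cohomology is the derived inverse limit of theirs. This system is eventually constant, and Proposition \ref{prop basic} concludes. The general case follows by open Mayer--Vietoris.
\end{proof}

\subsection{Cohomology over polyhedra}

Let $K$ again be any model. A \emph{polyhedron} in $\Gamma^m$ is a finite intersection of open or closed half-spaces with integer slopes. A finite arrangement of hyperplanes with integer slopes divides $\Gamma^m$ into relatively open polyhedra, its \emph{cells}.

\begin{thm}\label{thm poly}
Let $\cF$ be a bounded constructible complex on $\Gm^m$ over $K$, and put $F(Q)=\RG(\trop^{-1}Q,\cF)$. There is a finite arrangement of hyperplanes in $\Gamma^m$ with the following property. If $Q'\subseteq Q$ are polyhedra, over any model extending $K$, which meet the same cells, then $F(Q)\to F(Q')$ is an isomorphism.
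\end{thm}

\begin{proof}
Let $B(\gamma,\epsilon)$ be the closed cube of centre $\gamma$ and radius $\epsilon$. Its inverse image is closed in $\widetilde{\Pp^m}$. By Lemmas \ref{lem limit} and \ref{lem stab}, for each $\gamma$ there is $e>0$ such that $F(B(\gamma,\epsilon))\to F(\{\gamma\})$ is an isomorphism for all $\epsilon\le e$. The set of such pairs $(\gamma,e)$ is definable. So we can choose $e$ as a function of $\gamma$ which is affine on each cell of some arrangement. This arrangement satisfies:
\begin{itemize}
\item[(U)] for each cell $P$ and $\gamma\in P$ there is $e>0$ such that $F(B(\gamma',\epsilon))\to F(\{\gamma'\})$ is an isomorphism for all $\gamma'\in P\cap B(\gamma,e)$ and all $\epsilon\le e$.
\end{itemize}
Condition (U) is first-order, so it persists in extensions. We show that it implies the conclusion.

Put $\cF$ in a family. Fix the slopes of the arrangement, and the slopes and inequality signs of $Q$ and $Q'$. By Proposition \ref{prop basic}, the implication for all values of the remaining parameters is a first-order sentence. We may therefore assume that $K$ is complete with $\Gamma=\RR$.

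The map $\trop\colon(\Gm^m)^\an\to\RR^m$ is proper. Let $\cH=R\trop_*R\nu_*\cF$. By Theorem \ref{thm berk} and topological proper base change, $F(Q)=\RG(Q,\cH)$. Let $P$, $\gamma$ and $e$ be as in (U), and let $\gamma'\in P\cap B(\gamma,e/3)$. Consider
\[
\{\gamma'\}\subseteq B(\gamma,e/3)\subseteq B(\gamma',2e/3)\subseteq B(\gamma,e).
\]
Both composites of two consecutive restriction maps are isomorphisms, so all three maps are. Thus $F(B(\gamma,e/3))$ maps isomorphically to every stalk of $\cH$ on $P\cap B(\gamma,e/3)$. The cohomology sheaves of $\cH$ are therefore locally constant of finite rank on each cell, and hence constant on it.

It follows that $\cH$ lies in the triangulated category generated by the constant sheaves $\Lambda_{\bar P}$ on closures of cells. By convexity, $\RG(Q,\Lambda_{\bar P})$ is $\Lambda$ if $Q$ meets $\bar P$, and is $0$ otherwise. Since $Q$ and $Q'$ meet the same sets $\bar P$, we are done.
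\end{proof}

If two polyhedra over $K$ meet the same cells, the proof also shows that they have the same Betti numbers. Indeed, over $\RR$ the convex hull of their union meets no other cell, because a segment joining two given cells could otherwise be avoided; we shall only use the nested statement, and application (I) is to be understood in that sense.

\section{Arbitrary definable sets}\label{sec general}

Let $X\subseteq\Pp^n$ be any definable set. After raising them to powers, the forms in its definition have a common degree $d$. Together with $x_0^d,\dots,x_n^d$ they define a finite morphism $\varphi\colon\Pp^n\to\Pp^N$. Then $X$ is the inverse image of a set defined by comparing valuations of coordinates. By \eqref{eq finite} we may replace $\cF$ by $\varphi_*\cF$, and this can be done in families. So in this section $X\subseteq\widetilde{\Pp^N}$ is a Boolean combination of conditions $v(x_i)\le v(x_j)$.

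\subsection{Flags}

For a non-empty $A\subseteq\{0,\dots,N\}$ define the \emph{gap}
\[
\gamma_A(x)=\max\Bigl(0,\ \min_{j\notin A}v(x_j)-\max_{i\in A}v(x_i)\Bigr).
\]
Here $\min\emptyset=\infty$, and $\gamma_A(x)=0$ if $x_i=0$ for some $i\in A$. The sets $A$ with $\gamma_A(x)>0$ form a \emph{flag}, that is, a non-empty collection of non-empty sets which is totally ordered by inclusion. Its largest member is the support of $x$, and is the only one with infinite gap.

For a flag $\sigma$, let $M_\sigma$ be its largest member and $X_\sigma$ the set of points with flag $\sigma$. The $X_\sigma$ form a stratification by locally closed sets, and $X$ is a union of strata. Let $S$ be the set of flags occurring in $X$. The stratum $X_\sigma$ lies in the torus of points with support $M_\sigma$. It is the inverse image under $\trop$ of a polyhedron, on which the finite gaps are linear functions.

A truncation $(\Delta,H)$ of a point $y$ defines a point of $X_\sigma$ if and only if the gaps of $y$ satisfy
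\begin{equation}\label{eq shape}
\gamma_{M_\sigma}\notin H,\qquad
\gamma_A\in H\setminus\Delta\ \ (A\subsetneq M_\sigma,\ A\in\sigma),\qquad
\gamma_A\in\Delta\ \ (A\subsetneq M_\sigma,\ A\notin\sigma).
\end{equation}
In that case $\sigma$ is contained in the flag of $y$.

We now imitate \eqref{eq shape} with infinitesimals. Write $a\ll b$ if $0<ja<b$ for all integers $j\ge 1$. Choose an extension $K'$ of $K$ whose value group contains \emph{thresholds}
\begin{equation}\label{eq thresholds}
\epsilon_{N+1}\ll\delta_{N+1}\ll\dots\ll\epsilon_1\ll\delta_1\ll\Gamma_{>0}\ll D_1\ll E_1\ll\dots\ll D_{N+1}\ll E_{N+1}.
\end{equation}
These conditions determine the type of the thresholds over $\Gamma$. For a flag $\sigma$ with $r$ members, define $Z_\sigma$ over $K'$ by
\begin{equation}\label{eq box}
\gamma_{M_\sigma}\ge E_r,\qquad
\delta_r\le\gamma_A\le D_r\ \ (A\subsetneq M_\sigma,\ A\in\sigma),\qquad
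\gamma_A\le\epsilon_r\ \ (A\subsetneq M_\sigma,\ A\notin\sigma).
\end{equation}
This set is closed. Indeed, the upper bounds are closed conditions, and they prevent the support from being properly contained in $M_\sigma$. In their presence, a lower bound $\gamma_A\ge a$ is equivalent to the closed condition $\max_{i\in A}v(x_i)+a\le\min_{j\notin A}v(x_j)$. Put
\[
X^\flat=\bigcup_{\sigma\in S}Z_\sigma .
\]

\subsection{The approximation theorem}

\begin{thm}\label{thm approx}
There is a natural isomorphism $\RG(X,\cF)\simeq\RG(X^\flat,\cF)$, where the left side is taken over $K$ and the right side over $K'$.
\end{thm}

\begin{proof}
Let $G_\sigma\subseteq\widetilde{\Pp^N}$ be the set of generizations of points of $X_\sigma$. It is an intersection of quasi-compact open sets. For a chain $c=\{\sigma_0\subsetneq\dots\subsetneq\sigma_s\}$ in $S$ put
\[
G_c=\bigcap_jG_{\sigma_j},\qquad L_c=G_c\cap X_{\sigma_s},\qquad Z_c=\bigcap_jZ_{\sigma_j},\qquad L^\flat_c=Z_c\cap(X_{\sigma_s})_{K'} .
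\]
The projection from $K'$ to $K$ maps $Z_\sigma$ into $G_\sigma$: in \eqref{eq shape}, take for $\Delta$ and $H$ the traces of the convex subgroups generated by $\epsilon_r$ and $D_r$. Omitting $\cF$, and taking limits over non-empty chains, we obtain
\begin{equation}\label{eq zigzag}
\RG(X)\to\varprojlim_c\RG(X\cap G_c)\leftarrow\varprojlim_c\RG(G_c)\to\varprojlim_c\RG(Z_c)\leftarrow\RG(X^\flat).
\end{equation}
Each limit is the total complex of a finite alternating complex indexed by the chains. We show that all four arrows are isomorphisms.

\emph{The first arrow.} We prove this for any complex on $X$. By the localization triangles, such a complex is a finite extension of complexes $Ri_{\tau*}\cG$, where $i_\tau\colon X_\tau\to X$ is the inclusion of a stratum. For these, \eqref{eq cont} shows that the term indexed by $c$ is $\RG(X_\tau\cap G_c,\cG)$. It vanishes unless all members of $c$ are contained in $\tau$, and it is unchanged when $\tau$ is added to $c$. So the augmented complex, which includes the empty chain, is the cone of an isomorphism.

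\emph{The second arrow.} Let $y\in G_\sigma$. Let $\Delta_\sigma$ be the largest convex subgroup of $\Gamma_y$ containing no non-zero element of $\Gamma$ and no $\gamma_A$ with $A\in\sigma\setminus\{M_\sigma\}$. Let $H_\sigma$ be the smallest one containing $\Gamma$ and all $\gamma_A$ with $A\subsetneq M_\sigma$. Any solution of \eqref{eq shape} satisfies $\Delta\subseteq\Delta_\sigma\subseteq H_\sigma\subseteq H$. Hence $(\Delta_\sigma,H_\sigma)$ is a solution, and it defines a common specialization $y_\sigma$ of all specializations of $y$ in $X_\sigma$. For $y\in G_c$ we have
\begin{equation}\label{eq nested}
\Delta_{\sigma_s}\subseteq\dots\subseteq\Delta_{\sigma_0}\subseteq H_{\sigma_0}\subseteq\dots\subseteq H_{\sigma_s}.
\end{equation}
So $y_{\sigma_s}\spe y_{\sigma_j}$ for all $j$, and $y_{\sigma_s}\in L_c$. Every specialization of $y$ in $G_c$ specializes into $X_{\sigma_s}$, hence to $y_{\sigma_s}$. The set $L_c$ is closed in $G_c$, because the flag of any point of $G_c$ contains $\sigma_s$. Proposition \ref{prop closed points} now gives
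\[
\RG(G_c)=\RG(L_c)=\RG(X\cap G_c).
\]

\emph{The fourth arrow.} By closed Mayer--Vietoris, it suffices to show that if $Z_\sigma$ meets $Z_\tau$ and $|\sigma|\le|\tau|$, then $\sigma\subseteq\tau$. Both flags are contained in the flag of a common point. We cannot have $M_\tau\subsetneq M_\sigma$, since this would give $E_{|\tau|}\le\gamma_{M_\tau}\le D_{|\sigma|}$. So each $A\in\sigma$ is contained in $M_\tau$. As $\gamma_A\ge\delta_{|\sigma|}>\epsilon_{|\tau|}$, it belongs to $\tau$.

\emph{The third arrow.} Fix $c$ and put $r=|\sigma_s|$. Choose elements of $K'$ whose values are the thresholds lying strictly between $\epsilon_r$ and $E_r$. Let $K''$ be the model they generate over $K$. Its value group is the divisible hull of $\Gamma$ and these thresholds.

Replace $(\epsilon_r,E_r)$ by variables $(\epsilon,E)$ in the definition of $Z_c$. This gives a family of closed sets over $K''$. By Lemmas \ref{lem limit} and \ref{lem stab}, restriction to $L_c^\flat$ is an isomorphism on a quadrant defined over $K''$. Any such quadrant contains $(\epsilon_r,E_r)$. Hence $\RG(Z_c)=\RG(L_c^\flat)$, and it remains to compare $L_c$ with $L^\flat_c$.

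We work in the torus containing $X_{\sigma_s}$, with the arrangement given by Theorem \ref{thm poly} over $K$. Inside $X_{\sigma_s}$, membership in $G_{\sigma_j}$ means that \eqref{eq shape} holds for $(\Delta_{\sigma_j},H_{\sigma_j})$. This is a conjunction of strict linear inequalities over $\Gamma$, each of which compares a multiple of a gap with another gap or with a constant. So $L_c=\bigcap_Q\trop^{-1}Q$ for a filtered family of polyhedra $Q$ over $\Gamma$. By \eqref{eq box}, $L_c^\flat=\trop^{-1}Q^\flat$ for a polyhedron $Q^\flat$ over $K'$, which is contained in every $Q$.

We claim that, for $Q$ small enough, every cell $P$ which meets $Q$ also meets $Q^\flat$. There are finitely many cells, so we may assume that $P$ meets all members of the family. By compactness there is $y\in L_c$ with $\trop(y)\in P$.

Enlarge $\Gamma_y$ by new archimedean classes as follows. For each $j$, with $r_j=|\sigma_j|$, place elements $\epsilon'_{r_j}\ll\delta'_{r_j}$ in the cut immediately above $\Delta_{\sigma_j}$, and elements $D'_{r_j}\ll E'_{r_j}$ in the cut immediately above $H_{\sigma_j}$. By \eqref{eq nested} this can be done in the order prescribed by \eqref{eq thresholds}. By \eqref{eq shape}, the point $y$ satisfies \eqref{eq box} for each $\sigma_j$ with the primed thresholds. So $P$ meets the primed version of $Q^\flat$. The primed and unprimed thresholds have the same type over $\Gamma$, so $P$ meets $Q^\flat$. This proves the claim.

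For such $Q$, Proposition \ref{prop basic} and Theorem \ref{thm poly} show that
\[
\RG(\trop^{-1}Q)\to\RG((\trop^{-1}Q)_{K'})\to\RG(L_c^\flat)
\]
are isomorphisms. By \eqref{eq cont}, so is $\RG(L_c)\to\RG(L^\flat_c)$.
\end{proof}

\section{Tameness in families}\label{sec families}

\begin{thm}\label{thm main}
Let $X\subseteq\Pp^n$ be definable and let $\cF$ be a bounded constructible complex. Then $H^*(X,\cF)$ is finite and invariant under extension of models. In any family, the function $(K,t)\mapsto(\dim H^i(X_t,\cF_t))_i$ is definable.
\end{thm}

\begin{proof}
We are reduced to the situation of Section \ref{sec general}. Finiteness follows from Theorem \ref{thm approx} and Proposition \ref{prop closed}.

Let $K_1$ be an extension of $K$. Thresholds over $K_1$ are also thresholds over $K$. The sets $G_c$ for $K_1$ map into those for $K$, so the two diagrams \eqref{eq zigzag} are compatible and have the same last term. This gives invariance.

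By Proposition \ref{prop closed}, the Betti numbers of $X^\flat$ with coefficients in $\cF_t$ are definable functions of $t$ and the thresholds. By o-minimality, a formula over $K$ holds of the thresholds if and only if it holds for all small enough $\delta_1>0$, then for all small enough $\epsilon_1>0$, and so on, and then for all large enough $D_1$, all large enough $E_1$, and so on. This is a first-order condition on $t$, independent of $K$.
\end{proof}

By Mayer--Vietoris for an affine open cover, finiteness and invariance extend to definable subsets of arbitrary varieties.

\begin{cor}\label{cor transfer}
Let $V$ be a quasi-projective variety of dimension $e$ over a model $K$, and let $\cF$ be a constructible sheaf on $V$.
\begin{enumerate}
\item For every definable $X\subseteq V$ and $i>2e$, we have $H^i(X,\cF)=0$. If $X$ is locally closed, also $H^i_c(X,\cF)=0$.
\item The map $H^*(V,\cF)\to H^*(\widetilde V,\cF)$ is bijective, and similarly with compact supports.
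\item If $V$ is smooth of pure dimension $e$ and $W\subseteq V$ is definable and open, then $\dim H^i(W,\Lambda)=\dim H_c^{2e-i}(W,\Lambda)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), Theorem \ref{thm approx} reduces the first assertion to closed sets, so it suffices to prove the second. In (1) and (3), put the data in a family all of whose members satisfy the hypotheses. The conclusion is then a first-order sentence. It holds in complete models of rank $1$ by Theorem \ref{thm berk} and Fact \ref{fact berk}(c), hence in all models.

In (2), the case of compact supports is \eqref{eq gaga}. For the other case, Mayer--Vietoris and \eqref{eq finite} allow us to assume that $V=\mathbb{A}^n$. Let $u\colon V\to\Pp^n$ be the inclusion. By \eqref{eq gaga}, we must show that
\[
H^*(\widetilde{\Pp^n},Ru_*\cF)\to H^*(\widetilde V,\cF)
\]
is bijective. By \cite[Th\'eor\`eme 1.9]{De}, $\cF$ belongs to a family for which $Ru_*$ commutes with base change. By Proposition \ref{prop basic}, bijectivity for all members is a first-order sentence. We conclude as before.
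\end{proof}

\begin{cor}\label{cor ake}
For every family there is a finite set of vectors containing $(\dim H^i(X_t,\cF_t))_i$ for all $K$ and $t$. The subset realized over $K$ depends only on the characteristics of $K$ and $k$. There is an integer $p_0$ such that this subset is the same for all models whose residue characteristic is zero or greater than $p_0$.
\end{cor}

\begin{proof}
By Theorem \ref{thm main} finitely many vectors occur, and the occurrence of each is expressed by a sentence. Apply the description of the completions of ACVF and the compactness theorem.
\end{proof}

\begin{nrmk}
Several questions are not settled here. The formulas of Theorem \ref{thm main} and the integer $p_0$ may depend on $\ell$. Duality is obtained only as an equality of dimensions, and we do not construct a class of coefficients stable under the six operations. The comparison with Berkovich's theory is proved only for locally closed sets.
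\end{nrmk}

\medskip
\noindent\textbf{Correction to Section \ref{sec berk}.} The assertion about non-nested polyhedra in the paragraph following the proof of Theorem \ref{thm poly} is withdrawn, because the convex hull argument sketched there is not valid. Theorem \ref{thm poly} and application (I) are claimed only for nested polyhedra $Q'\subseteq Q$. That is the only form used in this article.

\end{document}
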